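\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\Pi^{\mathrm{sym}}_N}
\renewcommand{\d}{{\mathrm d}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Var}{Var}
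\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The many-particle limit of entropy-transport]{The many-particle limit of entropy-transport with Riesz and logarithmic costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour of multi-marginal entropy-transport in $\R^d$ as the number of marginals tends to infinity, for the logarithmic cost and all Riesz costs $|x|^{-s}$ with $0<s<d$. After the mean-field term is removed, the functional $\Gamma$-converges to a free energy of stationary point processes, and the limit is the same with and without the marginal constraint. This proves the local density approximation at positive temperature and extends the large deviation principle of Lebl\'e and Serfaty to $s<d-2$. For $s>0$ and positive temperature we also prove that every minimizer of the free energy is a Gibbs point process and is not number rigid.
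\end{abstract}

\maketitle

\section{Introduction}

Let $\rho$ be a probability density on $\R^d$. This paper is about the limit $N\to\infty$ of the entropy-transport problem
\begin{equation}\label{eq:ET}
I_{N,\eps}[\rho]=\inf_{\gamma\in\Sym(\rho)}\big(C_0[\gamma]+\eps E[\gamma]\big).
\end{equation}
Here $\Sym(\rho)$ consists of the symmetric probability measures on $(\R^d)^N$ with marginals $\rho$, $E[\gamma]$ is the entropy relative to the Lebesgue measure, and $C_0[\gamma]=\int c\,\d\gamma$ with
\[
c(x_1,\dots,x_N)=\sum_{i<j}w(x_i-x_j),\qquad
w(x)=\begin{cases}|x|^{-s}&\text{if }0<s<d,\\ -\log|x|&\text{if }s=0.\end{cases}
\]

For fixed $N$, A.~Gerolin, A.~Kausamo and T.~Rajala \cite{GKR} proved existence of minimizers, $\Gamma$-convergence as $\eps\to0$, and a duality formula. The problem is used to compute and to model the correlation energy of many electrons \cite{BCN,GGG}. One therefore wants to know its value and the structure of its minimizers when $N$ is large.

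For $s>0$ and every bounded $\rho$ of finite entropy we show that, uniformly in $\eps\ge0$,
\begin{equation}\label{eq:main}
I_{N,\eps}[\rho]=N^2D(\rho)+\eps N\!\int\rho\log\rho+\int(N\rho)^{1+\frac sd}f\Big(\frac{\eps}{(N\rho)^{s/d}}\Big)\d x+o\big(N^{1+\frac sd}\big).
\end{equation}
Here $D(\rho)=\frac12\iint w(x-y)\rho(x)\rho(y)\,\d x\,\d y$, and $f(T)$ is the excess free energy per particle of the homogeneous Riesz gas of unit density at temperature $T$. The formula comes from a $\Gamma$-convergence theorem that also describes the optimal plans. If $\eps=TN^{s/d}$ with $T>0$, then their averaged blow-ups at the scale $N^{-1/d}$ converge, along subsequences, to stationary Gibbs point processes.
\medskip

\noindent\textbf{Brief comments on the consequences}

\noindent\textit{The regularization parameter:} By \eqref{eq:main}, and up to the explicit term $\eps N\int\rho\log\rho$, the regularized problem reproduces the correlation energy $I_{N,0}-N^2D$ to leading order if and only if $\eps=o(N^{s/d})$ (Corollary \ref{cor:uniform}). For electrons in $\R^3$ the threshold is $N^{1/3}$.
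\medskip

\noindent\textit{Classical Density Functional Theory:} Formula \eqref{eq:main} is the local density approximation for the canonical free energy at prescribed density. At $\eps=0$ the first term is due to C.~Cotar, G.~Friesecke and B.~Pass \cite{CFP}. The next one is due to M.~Lewin, E.~Lieb and R.~Seiringer \cite{LLS1} and to C.~Cotar and M.~Petrache \cite{CP1}. At positive temperature, M.~Jex, M.~Lewin and P.~Madsen \cite{JLM} proved the approximation for short-range interactions in the grand-canonical ensemble. To our knowledge the long-range case was open, including the Coulomb case.
\medskip

\noindent\textit{Large deviations for Riesz gases:} T.~Lebl\'e and S.~Serfaty \cite{LS} proved a large deviation principle for the microscopic configurations of a Riesz gas when $s\ge d-2$, under regularity assumptions on the equilibrium measure. See also \cite{AS} for the Coulomb case. Their proof screens an electric field, and this requires $s\ge d-2$. Theorem \ref{thm:ldp} gives the principle for all $0\le s<d$, with no smoothness assumption on the density or on its support.
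\medskip

\noindent\textit{Infinite Gibbs states:} The central question of M.~Lewin's survey \cite{Lew} is how to describe an infinite Riesz gas by an equilibrium equation when $s<d$. D.~Dereudre and T.~Vasseur \cite{DV} obtained such equations, and the absence of number rigidity, for $d-1<s<d$. E.~Thoma \cite{Th} proved non-rigidity for Coulomb gases in $d\ge3$. The logarithmic gases in $d=1,2$ are treated in \cite{DHLM,Leb2}, and further partial results are in \cite{Lew}. Theorem \ref{thm:gibbs} gives the grand-canonical equation and non-rigidity for all $0<s<d$, at every positive temperature, and for every minimizer of the free energy.

\subsection*{An explicit example}
Take the logarithmic cost on the line and fix $\eps>0$. In this case $f$ can be computed (Remark \ref{rem:gas}). For every bounded and compactly supported $\rho$ we obtain
\[
I_{N,\eps}[\rho]=N^2D(\rho)-\frac N2\log N+N\Big[\Big(\eps-\frac12\Big)\!\int\rho\log\rho+\frac12\log\frac{e\eps}{\pi}+\eps\log\Gamma\Big(1+\frac1{2\eps}\Big)\Big]+o(N).
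\]

\subsection*{Organization of the paper}
Section \ref{sec:setting} rewrites \eqref{eq:ET} in terms of point processes and defines the limiting energy. Section \ref{sec:gamma} contains the $\Gamma$-convergence and the proof of \eqref{eq:main}. Large deviations and the dual problem are treated in Section \ref{sec:ldp}, and the Gibbs property in Section \ref{sec:gibbs}.

\subsection*{Strategy of the main proof and some technical remarks}
Everything rests on Theorem \ref{thm:gamma}. Its part (I), the lower bound, does not use the marginal constraint. We write the energy as an integral over length scales of variances and apply Fatou's lemma.

In part (II) we have to build a transport plan from a given stationary process. The marginal constraint helps here, because independent blocks with exact marginals do not interact on average, whatever the range of $w$. This replaces screening. It remains to produce one block with a fixed number of points. We restrict the process to a union of balls and let a thin fluid absorb the fluctuation of the number of points. A Fourier estimate, Lemma \ref{lem:fourier}, shows that this has negligible cost for \emph{every} process of finite energy. The curved boundary matters: for $s\le d-2$, cutting a lattice along a coordinate cube creates surface charges whose energy is not negligible (compare \cite{LL}).

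We obtain no rate of convergence. We also do not claim that the limiting process is unique, since phase transitions are expected.
\medskip

\noindent\emph{Related works:} At zero temperature, the equality of the constrained and unconstrained energies was proved for $s\ge d-2$ in \cite{CP2,LLS2,Lau}, and recently for quantum electrons in \cite{Cs}. The additivity over independent blocks is used in \cite{LLS1,CP1}, and the idea of a compensating fluid comes from \cite{LLS2}. Lemma \ref{lem:fourier} plays the role of the Graf--Schenker inequality \cite{GS}. The decomposition into scales is of Fefferman--de la Llave type \cite{FdL}. Energies of point processes defined through pair correlations are studied in \cite{Leb1}. For expansions in $\eps$ with a fixed number of marginals, see \cite{NPPT}.

\section{The entropy-transport cost at the microscopic scale}\label{sec:setting}

Throughout, $d\ge1$, $0\le s<d$, and $\rho$ is a probability density such that
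\begin{align*}
&\rho\le\Lambda\text{ for some }\Lambda<\infty,\tag{A}\\
&\rho\text{ has compact support if }s=0.\tag{B}
\end{align*}
Whenever $E[\gamma]$ or $I_{N,\eps}$ appears, we also assume $\rho\log\rho\in L^1$. We put $L=N^{1/d}$, $\rho_N=\rho(\cdot/L)$ and $Q_\ell=(0,\ell)^d$, and we let $B_R$ be the open ball of radius $R$ about $0$. We fix $T\ge0$, with the convention $0\cdot\infty=0$.

A \emph{configuration} is a locally finite sum of Dirac masses. The space $\NN$ of configurations carries the vague topology. We write $|X|$ for the number of points of $X$, $X(\varphi)=\int\varphi\,\d X$, and $\theta_yX$ for the translate of $X$ by $-y$. A \emph{point process} is a random configuration. It has \emph{intensity} $b$ if $\E X(\varphi)=\int\varphi b$ for all $\varphi\ge0$. The Poisson law of intensity $b$ is $\Poi(b)$. Inside the Kullback--Leibler divergence $\KL$ we identify a process with its law.

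For $X=\sum_{i=1}^n\delta_{y_i}$ and a possibly signed $b\in L^1\cap L^\infty$, let
\[
H(X|b)=\sum_{i<j}w(y_i-y_j)-X(w*b)+D(b).
\]
If $s=0$ we always require that $b$ has compact support and $\int b=|X|$. When $X$ has intensity $b$, we have $\E H(X|b)=\E\sum_{i<j}w(y_i-y_j)-D(b)$.

We identify a symmetric probability measure $\gamma$ on $(\R^d)^N$ with the $N$-point process $X=\sum_i\delta_{Lx_i}$. Then $\gamma\in\Sym(\rho)$ if and only if $X$ has intensity $\rho_N$. A change of variables gives
\begin{equation}\label{eq:split}
c(x_1,\dots,x_N)-N\sum_iw*\rho(x_i)+N^2D(\rho)=N^{s/d}H(X|\rho_N)-\alpha_N,
\end{equation}
where $\alpha_N=\frac1{2d}N\log N$ if $s=0$ and $\alpha_N=0$ otherwise. For every probability density $\pi$,
\begin{equation}\label{eq:poisson}
\KL\big(X|\Poi(\pi(\cdot/L))\big)=\KL(\gamma|\pi^{\otimes N})+\beta_N,\qquad\beta_N=\log(N!\,e^NN^{-N})=O(\log N).
\end{equation}
For a finite point process $X$ we define
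\[
\CC_N[X]=\frac1N\Big(\E H(X|\rho_N)+T\KL\big(X|\Poi(\rho_N)\big)\Big).
\]
Thus, for $\gamma\in\Sym(\rho)$ and $\eps=TN^{s/d}$,
\begin{equation}\label{eq:rescaled}
C_0[\gamma]+\eps E[\gamma]=N^2D(\rho)-\alpha_N+N^{1+\frac sd}\Big(\CC_N[X]+T\!\int\rho\log\rho-\frac{T\beta_N}N\Big).
\end{equation}

\subsection{Some properties of the entropy}
We use the standard properties of $\KL$. It is convex and jointly lower semicontinuous, it obeys the chain rule, it decreases under Markov kernels, and it is superadditive when the second measure is a product. If a finite process $X$ has intensity $b$, then
\begin{equation}\label{eq:change}
\KL\big(X|\Poi(b')\big)=\KL\big(X|\Poi(b)\big)+\int\Big(b\log\frac b{b'}-b+b'\Big),
\end{equation}
and the last integrand is nonnegative. The \emph{specific entropy} of a stationary law $P$ of intensity $r$ is
\[
\EE(P)=\sup_{\ell>0}\ \ell^{-d}\KL\big(P|_{Q_\ell}\,\big|\,\Poi(r\one_{Q_\ell})\big).
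\]
By superadditivity, the supremum is also the limit as $\ell\to\infty$ \cite{GZ}.

\subsection{Some properties of the cost}
Fix a radial $\psi\in C_c^\infty(B_{1/2})$ with $\psi\ge0$, $\psi(0)>0$ and $\int\psi^2=1$. Put $\psi_a=a^{-d/2}\psi(\cdot/a)$ and $g=\psi*\psi$, so that $\psi_a*\psi_a=g(\cdot/a)$ and $g(0)=1$. By homogeneity if $s>0$, and by Frullani's formula if $s=0$,
\[
w(x)=\int_0^\infty\big(g(x/a)-1+\kappa(a)\big)\,\d\mu(a),\qquad\d\mu=c_s\,a^{-s-1}\d a.
\]
Here $c_s>0$ and $\kappa=1$ if $s>0$, while $c_0=1$ and $\kappa(a)=1-g(e_1/a)$ if $s=0$. In both cases $0\le\kappa\le1$, $\kappa=1$ on $(0,1]$, and $\int_1^\infty\kappa\,\d\mu<\infty$. It follows that
\begin{equation}\label{eq:scales}
H(X|b)=\frac12\int_0^\infty\Big(\|\psi_a*(X-b)\|_2^2-|X|\kappa(a)\Big)\d\mu(a).
\end{equation}
We often split this integral at $a=1$. The part $a<1$ is the energy $H$ with $w$ replaced by the nonnegative integrable kernel $w_0=\int_0^1g(\cdot/a)\,\d\mu(a)$, which vanishes outside $B_1$. For the other part we write
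\[
\|\sigma\|_*^2=\int_1^\infty\|\psi_a*\sigma\|_2^2\,\d\mu(a).
\]
If $0\le b\le\Lambda$, expanding the square gives $\|\psi_a*(X-b)\|_2^2\ge|X|(1-Ca^d)$. So the integrand of \eqref{eq:scales} is at least $-|X|\min(\kappa(a),Ca^d)$, which is $\mu$-integrable, and
\begin{equation}\label{eq:stability}
H(X|b)\ge\tfrac12\|X-b\|_*^2-C|X|.
\end{equation}

For a stationary law $P$ of intensity $r\in(0,\infty)$ we define
\[
\WW(P)=\frac12\int_0^\infty\big(V_a(P)-r\kappa(a)\big)\,\d\mu(a),\qquad V_a(P)=\Var_PX(\psi_a)\in[0,\infty].
\]
Let $\rho^{(2)}$ be the reduced pair correlation measure of $P$, defined by $\E\sum_{i\ne j}\phi(y_i)\varphi(y_j-y_i)=\int\phi\int\varphi\,\d\rho^{(2)}$. Then
\begin{equation}\label{eq:pair}
V_a(P)=r+\int g(x/a)\,\d\rho^{(2)}(x)-r^2a^d\!\int g.
\end{equation}
Hence $\WW(P)$ is well defined, and $\WW(P)\ge-Cr$ for $r\le\Lambda$. Formally, $\WW(P)=\frac12\int w\,\d(\rho^{(2)}-r^2)$.

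Let $e_T(r)$ be the infimum of $\WW+T\EE$ over the stationary laws of intensity $r$, let $e_T(0)=0$, and put $f(T)=e_T(1)$. Dilating a law of intensity $1$ by the factor $r^{-1/d}$ multiplies $\EE$ by $r$ and replaces $V_a$ by $rV_{ar^{1/d}}$. Therefore
\begin{equation}\label{eq:scaling}
e_T(r)=r^{1+\frac sd}f(Tr^{-\frac sd})\quad\text{if }s>0,\qquad e_T(r)=rf(T)-\frac{r\log r}{2d}\quad\text{if }s=0.
\end{equation}

\begin{lemma}\label{lem:glue}
Let $X_1,\dots,X_m$ be independent processes, each with a fixed number of points, and with bounded intensities $b_1,\dots,b_m$. Then $X=\sum X_i$ and $b=\sum b_i$ satisfy
\[
\E H(X|b)=\sum_i\E H(X_i|b_i),\qquad\KL\big(X|\Poi(b)\big)\le\sum_i\KL\big(X_i|\Poi(b_i)\big).
\]
\end{lemma}
\begin{proof}
For $i\ne j$ the cross term $\iint w(x-y)\,\d(X_i-b_i)(x)\,\d(X_j-b_j)(y)$ has mean zero. Superposition maps $\bigotimes_i\Poi(b_i)$ to $\Poi(b)$, which gives the second claim.
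\end{proof}

\begin{lemma}\label{lem:fluid}
Let $b\ge0$ be bounded with integer mass $k$. If $s=0$, assume that $b$ is supported in a cube of side $\ell$. There is a $k$-point process $F$ of intensity $b$ with $\KL(F|\Poi(b))\le k$ and
\[
\E H(F|b)\le0\quad\text{if }s>0,\qquad\E H(F|b)\le C_d\sqrt{k\ell^d}\quad\text{if }s=0.
\]
\end{lemma}
\begin{proof}
Write $b$ as a sum of $k$ probability densities $b_i$ and take one independent point from each. Each one-point process has entropy $1$ relative to $\Poi(b_i)$ and mean energy $-D(b_i)$. For $s>0$, Lemma \ref{lem:glue} finishes the proof.

For $s=0$, parametrize the cube by a Hilbert curve, which is $\frac1d$-H\"older and preserves the normalized Lebesgue measure. Cut the parameter interval into $k$ intervals of $b$-mass one. The supports of the resulting $b_i$ have diameters $r_i$ with $\sum r_i^d\le C\ell^d$. By Jensen's inequality,
\[
-\sum_iD(b_i)\le\frac12\sum_i\log r_i\le\frac k{2d}\log\frac{C\ell^d}k\le C_d\sqrt{k\ell^d}.\qedhere
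\]
\end{proof}

We call this process the \emph{fluid} of intensity $b$.

\subsection{Empirical fields}
As in \cite{LS}, we record what a configuration looks like from each macroscopic point. The \emph{empirical field} of $X$ is the probability measure
\[
\bP_N[X]=\int\delta_{(x,\theta_{Lx}X)}\,\rho(x)\,\d x\qquad\text{on }\R^d\times\NN.
\]
Let $\KK$ be the set of probability measures $\bP=\rho(x)\d x\otimes P^x$ with $\int X(B_R)\,\d\bP\le2\Lambda|B_R|$ for all $R$. This set is convex and narrowly compact. It contains $\bP_N[X]$ if $|X|\le2N$, and $\E\bP_N[X]$ if $\E|X|\le2N$.

Choose a countable family of continuous functions $\phi_j(x)F_j(X)$ that separates measures, such that $|\phi_j|\le1$, $F_j$ depends only on $X|_{B_{R_j}}$, and $|F_j|\le\min(1,(2\Lambda|B_{R_j}|)^{-1})$. Then
\[
\dist(\bP,\bQ)=\sum_{j\ge1}2^{-j}\Big|\int\phi_jF_j\,\d(\bP-\bQ)\Big|
\]
metrizes $\KK$ and has convex balls. Adding one point to $X$ changes $\dist(\bP_N[X],\bQ)$ by at most $1/N$.

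\section{The $\Gamma$-convergence of the many-particle cost}\label{sec:gamma}

We call $\bP\in\KK$ \emph{admissible} if, for $\rho$-almost every $x$, the law $P^x$ is stationary with intensity $\rho(x)$. Define
\[
\CC[\bP]=\begin{cases}\displaystyle\int_{\{\rho>0\}}\big(\WW(P^x)+T\EE(P^x)\big)\,\d x&\text{if $\bP$ is admissible,}\\ +\infty&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{thm:gamma}
Let $0\le s<d$ and $T\ge0$, and let $\rho$ satisfy (A) and (B). For every $\bP\in\KK$ the following hold.
\begin{itemize}
\item[(I)] If $X_N$ are $N$-point processes with $\E\bP_N[X_N]\to\bP$, then $\liminf\CC_N[X_N]\ge\CC[\bP]$.
\item[(II)] If $\CC[\bP]<\infty$, there are $N$-point processes $X_N$ of intensity exactly $\rho_N$ such that $\E\dist(\bP_N[X_N],\bP)\to0$ and $\limsup\CC_N[X_N]\le\CC[\bP]$.
\end{itemize}
Consequently the functionals $\bQ\mapsto\inf\{\CC_N[X]:\E\bP_N[X]=\bQ\}$ $\Gamma$-converge to $\CC$ on $\KK$, whether the infimum is taken over $\Sym(\rho)$ or over all $N$-point processes.
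\end{theorem}

In particular, $\CC$ is lower semicontinuous and does not depend on $\psi$. We prove (I) first. The three subsections after that construct a single block, and Section \ref{sec:II} assembles the blocks.

\subsection{Proof of condition (I)}
Since $\KL\ge0$, part (I) follows from the next statement, applied along a subsequence with $\pi^N=\rho$. The extra generality is needed in Sections \ref{sec:ldp} and \ref{sec:gibbs}.

\begin{proposition}\label{prop:liminf}
Let $X_N$ be finite point processes with $\E|X_N|/N\to1$, and with $|X_N|=N$ if $s=0$. Suppose that $\E\bP_N[X_N]\to\bP$ and $\E H(X_N|\rho_N)\le CN$. Let $\pi^N\to\pi$ in $L^1$ be probability densities. Then $\bP$ is admissible, and
\begin{align}
\liminf\frac1N\E H(X_N|\rho_N)&\ge\int_{\{\rho>0\}}\WW(P^x)\,\d x,\label{eq:liminfW}\\
\liminf\frac1N\KL\big(X_N|\Poi(\pi^N(\cdot/L))\big)&\ge\int_{\{\rho>0\}}\EE(P^x)\,\d x+\KL(\rho|\pi).\label{eq:liminfE}
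\end{align}
\end{proposition}

\begin{proof}
Let $P_N^x$ be the law of $\theta_{Lx}X_N$. The first marginal of $\E\bP_N[X_N]$ is fixed, so the convergence holds in the sense of Young measures. That is,
\begin{equation}\label{eq:young}
\liminf\int_{\{\rho>0\}}P^x_N\big(G(x,\cdot)\big)\,\d x\ge\int_{\{\rho>0\}}P^x\big(G(x,\cdot)\big)\,\d x
\end{equation}
for all $G\ge0$ that are measurable in $x$ and continuous in $X$, with convergence if $G$ is bounded by an integrable function of $x$. For $\phi\in L^1$ and $F\in C_b(\NN)$ we have
\[
\int\phi(x)P_N^x(F\circ\theta_y)\,\d x=\int\phi(x-y/L)P_N^x(F)\,\d x.
\]
Translations are continuous in $L^1$, so $P^x$ is stationary for $\rho$-almost every $x$.

\emph{The energy.} Fix $a>0$. The functions $x\mapsto\psi_a*\rho_N(Lx)$ converge in $L^2$ to $\rho\int\psi_a$. By the triangle inequality and \eqref{eq:young},
\[
\liminf\frac1N\E\|\psi_a*(X_N-\rho_N)\|_2^2\ge\int_{\{\rho>0\}}\tilde V_a(x)\,\d x,\qquad\tilde V_a(x)=\E_{P^x}\Big(X(\psi_a)-\rho(x)\!\int\psi_a\Big)^2.
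\]
By \eqref{eq:stability} and Fatou's lemma, $\int_1^\infty\tilde V_a(x)\,\d\mu<\infty$ for $\rho$-almost every $x$. If $P^x$ has intensity $r$, then $\tilde V_a(x)\ge(r-\rho(x))^2a^d(\int\psi)^2$. Since $\int_1^\infty a^d\,\d\mu=\infty$, we get $r=\rho(x)$. Thus $\bP$ is admissible and $\tilde V_a(x)=V_a(P^x)$. Now \eqref{eq:liminfW} follows from Fatou's lemma in \eqref{eq:scales}, with the integrable minorant given before \eqref{eq:stability}, and from Fubini's theorem.

\emph{The entropy.} For $0\le\varphi\in C_c$ we have $\int_{\R^d}P_N^x(X(\varphi))\,\d x=N^{-1}\E|X_N|\int\varphi\to\int\varphi$. By \eqref{eq:young} and admissibility, the set $\{\rho>0\}$ already contributes $\int\varphi$ in the limit. So the contribution of $\{\rho=0\}$ tends to zero. On that set, let $P^x$ be the law of the empty configuration, with $\EE(P^x)=0$. Then $\one_B\d x\otimes P_N^x\to\one_B\d x\otimes P^x$ narrowly for every ball $B$.

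Fix $\ell$. Superadditivity over a grid of side $\ell$, averaged over the translations of the grid, gives
\[
\frac1N\KL\big(X_N|\Poi(\pi^N(\cdot/L))\big)\ge\ell^{-d}\int_B\KL\Big(P_N^x|_{Q_\ell}\,\Big|\,\Poi\big(\pi^N(x+\cdot/L)\one_{Q_\ell}\big)\Big)\d x.
\]
The integral is the relative entropy of two measures on pairs $(x,X|_{Q_\ell})$. The first measure converges narrowly. The second converges in total variation, because $\int\!\int_{Q_\ell}|\pi^N(x+y/L)-\pi(x)|\,\d y\,\d x\to0$. By joint lower semicontinuity, the lower limit is at least
\[
\int_B\ell^{-d}\KL\big(P^x|_{Q_\ell}\,\big|\,\Poi(\pi(x)\one_{Q_\ell})\big)\,\d x.
\]
Let $B\uparrow\R^d$ and $\ell\to\infty$. Fatou's lemma and \eqref{eq:change} give \eqref{eq:liminfE}.
\end{proof}

\subsection{Restricting a stationary process to a large set}
Let $X$ have a stationary law $P$ of intensity $r>0$ with $\WW(P)<\infty$. Let $A_0\subset Q_1$ be a finite union of disjoint closed balls, and put $A=\ell A_0$ and $\xi=(X-r)\one_A$. For each $\ell$, let $\nu$ be a probability density on $Q_\ell$ with $\nu\le C\ell^{-d}$. We neutralize a finite signed measure $\sigma$ by setting
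\[
\sN\sigma=\sigma-\sigma(\R^d)\,\nu.
\]

\begin{lemma}\label{lem:fourier}
As $\ell\to\infty$,
\[
\Var X(A)=o(\ell^{d+s})\qquad\text{and}\qquad\E\|\sN\xi\|_*^2\le|A|\int_1^\infty V_a(P)\,\d\mu(a)+o(\ell^d).
\]
\end{lemma}

\begin{proof}
We use $\hat\varphi(p)=\int\varphi(x)e^{-2\pi ip\cdot x}\d x$. Then $\|\sigma\|_*^2=\int|\hat\sigma|^2\omega$, where $\omega(0)=+\infty$ and
\[
\omega(p)=\int_1^\infty|\hat\psi_a(p)|^2\d\mu(a)=c_s|p|^{s-d}\int_{|p|}^\infty|\hat\psi(te_1)|^2t^{d-s-1}\d t.
\]
The function $\omega$ is continuous away from $0$, rapidly decreasing, and comparable to $|p|^{s-d}$ on $B_1$. In particular $\omega\le C\bar\omega$, where $\bar\omega(p)=\min(|p|^{s-d},|p|^{-d-1})$.

Some $V_a(P)$ is finite, so $X$ has locally finite second moments. Hence it has a Bartlett spectrum \cite[Chapter 8]{DVJ}. This is an even positive measure $S$ with $\sup_qS(q+B_1)<\infty$ such that
\[
\E\Big|X(\varphi)-r\!\int\varphi\Big|^2=\int|\hat\varphi|^2\,\d S
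\]
for all bounded, compactly supported $\varphi$. We have $\int\omega\,\d S=\int_1^\infty V_a\,\d\mu<\infty$, and therefore
\begin{equation}\label{eq:dominant}
S(\{0\})=0,\qquad\int\bar\omega\,\d S<\infty.
\end{equation}
The decay of Bessel functions gives $|\hat\one_{A_0}(p)|+|\nabla\hat\one_{A_0}(p)|\le C(1+|p|)^{-(d+1)/2}$. Thus
\begin{equation}\label{eq:bessel}
|\hat\one_A|^2+\ell^{-2}|\nabla\hat\one_A|^2\le C\ell^d\Theta_\ell,\qquad\Theta_\ell(p)=\ell^d(1+\ell|p|)^{-d-1}.
\end{equation}
For $\ell\ge1$ we have $\ell^{-s}\Theta_\ell\le\bar\omega$, and $\ell^{-s}\Theta_\ell\to0$ away from $0$. By \eqref{eq:dominant} and dominated convergence, $\int\Theta_\ell\,\d S=o(\ell^s)$. With \eqref{eq:bessel}, this proves that $v:=\Var X(A)=\E|\hat\xi(0)|^2$ is $o(\ell^{d+s})$.

\emph{Low frequencies.} Let $|p|\le1/\ell$. Write $\widehat{\sN\xi}(p)=(\hat\xi(p)-\hat\xi(0))+\hat\xi(0)(1-\hat\nu(p))$. We have $|1-\hat\nu(p)|\le C\ell|p|$, and \eqref{eq:bessel} gives $|\hat\one_A(q+p)-\hat\one_A(q)|^2\le C(\ell|p|)^2\ell^d\Theta_\ell(q)$. Hence
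\[
\E\int_{|p|\le1/\ell}|\widehat{\sN\xi}|^2\omega\le C\ell^d\int\Theta_\ell\,\d S\int_{|p|\le1/\ell}(\ell|p|)^2|p|^{s-d}\d p=o(\ell^d).
\]

\emph{High frequencies.} Let $\omega_\ell=\omega\one_{\{|p|>1/\ell\}}$. The neutralizing term satisfies
\[
\E\int|\hat\xi(0)\hat\nu|^2\omega_\ell\le Cv\,\ell^{d-s}\|\nu\|_2^2\le Cv\,\ell^{-s}=o(\ell^d).
\]
The main term is
\[
\E\int|\hat\xi|^2\omega_\ell=|A|\int\vartheta_\ell*\omega_\ell\,\d S,
\]
where $\vartheta_\ell=|\hat\one_A|^2/|A|\le C\Theta_\ell$ is an approximate identity of mass one. Fix $q\ne0$ and split $\int\vartheta_\ell(q-p)\omega_\ell(p)\,\d p$ at $|p|=|q|/2$. The part $|p|\ge|q|/2$ is at most $C\bar\omega(q)$ and tends to $\omega(q)$. The part $|p|<|q|/2$ is at most
\[
\frac C{\ell|q|^{d+1}}\int_{|p|<|q|}\omega_\ell\le\frac C{|q|^{d+1}}\int_{|p|<|q|}|p|\,\omega(p)\,\d p\le C\bar\omega(q),
\]
and it tends to $0$ because $\int\omega_\ell=O(\log\ell)$. By \eqref{eq:dominant} and dominated convergence, $\int\vartheta_\ell*\omega_\ell\,\d S\to\int\omega\,\d S$. The triangle inequality finishes the proof.
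\end{proof}

\subsection{Constructing one block}

\begin{proposition}\label{prop:block}
Let $X$ have a stationary law $P$ of intensity $r>0$ with $\WW(P)<\infty$, and let $\delta>0$. There are $\ell\ge1/\delta$ and $\tau>0$ with the following property. For every $h\colon Q_\ell\to[0,\Lambda]$ with $\int_{Q_\ell}|h-r|\le\tau$, there is a process $Z$ in $Q_\ell$, coupled with $X$, that has a fixed number of points and an intensity $b\le h$, and satisfies
\begin{equation}\label{eq:block}
\begin{gathered}
\E H(Z|b)\le\ell^d\big(\WW(P)+\delta\big),\qquad\KL\big(Z|\Poi(b)\big)\le\ell^d\big(\EE(P)+\delta\big),\\
\E\|Z-X\|_{TV(Q_\ell)}\le\delta\ell^d.
\end{gathered}
\end{equation}
\end{proposition}

The proof occupies this subsection and the next. We first build a process $Z_0$ that does not depend on $h$. Choose $A_0$ as above with $|A_0|=1-\eta$, where $\eta>0$ is small. Put
\[
b_0=r\one_A+\tfrac r2\one_{Q_\ell\setminus A},\qquad M=\int b_0=r|A|+\tfrac12\eta r\ell^d,
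\]
and let $\ell\to\infty$ through the values for which $M$ is an integer. The constants $C$ and the terms $o(\cdot)$ may depend on $P$ and $A_0$.

Let $G$ be the event $\{X(A)\le M\}$. Put $Y=X|_A$ on $G$ and $Y=0$ on $G^c$. Then $Y$ has an intensity $b_Y\le r\one_A$. Define
\[
k=M-|Y|\ge0,\qquad\bar k=\E k\ge\tfrac12\eta r\ell^d,\qquad\nu=(b_0-b_Y)/\bar k.
\]
Thus $\nu$ is a probability density on $Q_\ell$ with $\nu\le2\eta^{-1}\ell^{-d}$. Given $X$, let $F$ be the fluid of intensity $k\nu$, and set
\[
Z_0=Y+F.
\]
This process has exactly $M$ points, and its intensity is exactly $b_0$.

Let $v=\Var X(A)=o(\ell^{d+s})$. Chebyshev's inequality gives
\begin{equation}\label{eq:cheb}
P(G^c)\le Cv\ell^{-2d},\qquad\E\big(|Y|-r|A|\big)^2\le v+P(G^c)(r|A|)^2\le Cv=o(\ell^{2d}).
\end{equation}
It follows that
\begin{equation}\label{eq:small}
\Var k=o(\ell^{2d}),\qquad\|b_Y-r\one_A\|_1=o(\ell^d),\qquad\bar k=\tfrac12\eta r\ell^d+o(\ell^d).
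\end{equation}
In particular, for large $\ell$,
\begin{equation}\label{eq:close}
\E\|Z_0-X\|_{TV(Q_\ell)}\le\bar k+r\ell^d-\E|Y|\le2\eta r\ell^d.
\end{equation}

\subsection{The cost and the entropy of the block}

\begin{lemma}\label{lem:cost}
We have $\E H(Z_0|b_0)\le|A|\,\WW(P)+C_d\sqrt{\eta r}\,\ell^d+o(\ell^d)$.
\end{lemma}

\begin{proof}
Let $b'=b_0-k\nu=b_Y+(\bar k-k)\nu$, which has mass $|Y|$. Given $X$, the measure $F-k\nu$ has mean zero. Therefore
\[
\E H(Z_0|b_0)=\E H(Y|b')+\E H(F|k\nu).
\]
By Lemma \ref{lem:fluid} and Jensen's inequality, the last term is at most $C_d(\bar k\ell^d)^{1/2}$. We split $H(Y|b')=H_0+H_1$ according to $a<1$ and $a>1$ in \eqref{eq:scales}.

The term $H_0$ is the energy for the kernel $w_0\in L^1$. Replacing $b'$ by $b_Y$ changes it by at most $C\ell^d\|b'-b_Y\|_\infty\le C|k-\bar k|$, whose mean is $o(\ell^d)$. Since $w_0\ge0$ and $Y\le X|_A$, we obtain
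\begin{align*}
\E H_0&\le\frac{|A|}2\int w_0\,\d\rho^{(2)}-\frac12\int b_Y\,(w_0*b_Y)+o(\ell^d)\\
&=\frac{|A|}2\Big(\int w_0\,\d\rho^{(2)}-r^2\!\int w_0\Big)+o(\ell^d)=\frac{|A|}2\int_0^1(V_a-r)\,\d\mu+o(\ell^d).
\end{align*}
Here we used \eqref{eq:small} and \eqref{eq:pair}.

Next, $H_1=\frac12\|Y-b'\|_*^2-\frac12|Y|\int_1^\infty\kappa\,\d\mu$. Since $\bar k-k=|Y|-\E|Y|$, we have $Y-b'=\sN Y-\E\sN Y$. The mean minimizes the mean square deviation, so
\[
\E\|Y-b'\|_*^2\le\E\|\sN(Y-r\one_A)\|_*^2\le\E\|\sN\xi\|_*^2+P(G^c)\,\|\sN(r\one_A)\|_*^2.
\]
The function $\sN(r\one_A)$ is bounded by $C$, is supported in $Q_\ell$, and has integral zero. Its Fourier transform is therefore at most $C\ell^{d+1}|p|$. Using this for $|p|\le1/\ell$ and Plancherel's theorem for $|p|>1/\ell$, we get $\|\sN(r\one_A)\|_*^2\le C\ell^{2d-s}$. By \eqref{eq:cheb}, the last term above is at most $Cv\ell^{-s}=o(\ell^d)$. Lemma \ref{lem:fourier} now yields
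\[
\E H_1\le\frac{|A|}2\int_1^\infty(V_a-r\kappa)\,\d\mu+o(\ell^d).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:entropy}
We have $\KL(Z_0|\Poi(b_0))\le\ell^d\EE(P)+\eta r\ell^d+o(\ell^d)$.
\end{lemma}

\begin{proof}
Compare the law of $(Y,F)$ with $\Poi(b_Y)\otimes\Poi(\bar k\nu)$, which superposition maps to $\Poi(b_0)$. The number $k$ is a function of $Y$. So the chain rule, Lemma \ref{lem:fluid} and \eqref{eq:change} give
\[
\KL\big(Z_0|\Poi(b_0)\big)\le\KL\big(Y|\Poi(b_Y)\big)+\E\Big(k+k\log\frac k{\bar k}\Big)\le\KL\big(Y|\Poi(r\one_A)\big)+\bar k+\frac{\Var k}{\bar k}.
\]
Let $P_G$ be the law of $X|_A$ conditioned on $G$. The law of $Y$ is a mixture of $P_G$ and the law of the empty configuration, which has entropy $r|A|$ relative to $\Poi(r\one_A)$. By convexity,
\begin{align*}
\KL\big(Y|\Poi(r\one_A)\big)&\le P(G)\KL\big(P_G|\Poi(r\one_A)\big)+P(G^c)\,r|A|\\
&\le\KL\big(X|_A\,\big|\,\Poi(r\one_A)\big)+\log2+o(\ell^d).
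\end{align*}
The entropy in the last line is at most $\ell^d\EE(P)$, because $A\subset Q_\ell$. We conclude by \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
By \eqref{eq:close} and the two lemmas, we can fix first $A_0$ and then $\ell\ge1/\delta$ so that $(Z_0,b_0)$ satisfies \eqref{eq:block} with $\delta/2$. From now on the constants may depend on $\ell$.

If $\tau$ is small, there is $t\in(0,1)$ such that $b=h\one_A+th\one_{Q_\ell\setminus A}$ has mass $M$. Then $b\le h$ and $\tau':=\frac12\|b-b_0\|_1\le C\tau$. If $\tau'=0$, we take $Z=Z_0$. Otherwise we treat the points of $Z_0$ independently. A point $y$ is kept with probability $\min(1,b(y)/b_0(y))$. If it is not kept, it is replaced by an independent sample from the density $(b-b_0)_+/\tau'$. The resulting process $Z$ has $M$ points and intensity $b$. The same operation maps $\Poi(b_0)$ to $\Poi(b)$, so the entropy does not increase. The mean number of replaced points is $\tau'$, so $\E\|Z-Z_0\|_{TV}\le2\tau'$.

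Fix $\varsigma\in(s/d,1)$. Then $w\in L^{1/\varsigma}_{\rm loc}$, and the sampling density is at most $\Lambda/\tau'$. By H\"older's inequality, the mean interaction of a new point with any given point of $Q_\ell$ is at most $C(\tau')^{-\varsigma}$. Moreover, $w$ is bounded below on $Q_\ell-Q_\ell$, and $|D(b)-D(b_0)|\le C\tau'$. Therefore
\[
\E H(Z|b)\le\E H(Z_0|b_0)+C(\tau')^{1-\varsigma}+C\tau'.
\]
It remains to take $\tau$ small.
\end{proof}

\subsection{Proof of condition (II)}\label{sec:II}
Let $\CC[\bP]<\infty$, and fix $J\in\N$ and $\delta\in(0,\frac14)$. The constants may now depend on $\rho$, $T$ and $J$, but not on $\delta$ or $N$. Put
\[
u(x)=\WW(P^x)+T\EE(P^x),\qquad u_j(x)=\phi_j(x)\rho(x)P^x(F_j)\quad(j\le J),
\]
with the value $0$ on $\{\rho=0\}$. These functions are integrable, and $u\ge-C\rho$.

Almost every $x_0$ with $r=\rho(x_0)>0$ is a Lebesgue point of $\rho$, $u$, $u_j$ and $\phi_j\rho$, and is such that Proposition \ref{prop:block} applies to $P^{x_0}$. Apply it with tolerance $\delta r$ to get $\ell$ and $\tau$. On every sufficiently small cube centred at $x_0$, each of these functions deviates in mean from its value at $x_0$ by at most $\delta r$, and the mean of $|\rho-r|$ is at most $\delta\tau\ell^{-d}$. By Vitali's covering theorem there are finitely many disjoint such cubes $O_i$, with data $x_i,r_i,\ell_i,\tau_i$, for which
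\[
\int_{\R^d\setminus\bigcup O_i}(\rho+|u|)\le\delta.
\]
In particular, $\sum_ir_i|O_i|=1+O(\delta)$.

Consider the cubes $Q$ of a grid of side $\ell_i$ that are contained in $LO_i$. Call $Q$ \emph{good} if $\int_Q|\rho_N-r_i|\le\tau_i$. By Markov's inequality, for large $N$ the good cubes in $LO_i$ have total volume $Nv_i$ with $(1-2\delta)|O_i|\le v_i\le|O_i|$.

In each good cube take the process $Z_Q$ given by Proposition \ref{prop:block} for $h=\rho_N|_Q$. It has intensity $b_Q$ and is coupled with a process $X_Q$ of law $P^{x_i}$. We take the pairs $(Z_Q,X_Q)$ independent. By the last inequality in \eqref{eq:block}, $|Z_Q|\ge(1-\delta)r_i|Q|$. Hence $\rho_N-\sum b_Q$ is nonnegative and has an integer mass that is at most $C\delta N$. Let $F$ be an independent fluid with this intensity, and set
\[
X_N=F+\sum_QZ_Q.
\]
This process has $N$ points and intensity $\rho_N$. By Lemmas \ref{lem:glue} and \ref{lem:fluid}, where we use (B), and since $u\ge-C\rho$,
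\begin{equation}\label{eq:limsup}
\CC_N[X_N]\le\sum_iv_i\big(u(x_i)+(1+T)\delta r_i\big)+C\sqrt\delta\le\CC[\bP]+C\sqrt\delta.
\end{equation}

It remains to examine the empirical field. For $j\le J$, the choice of the cubes $O_i$ gives
\[
\int\phi_jF_j\,\d\bP_N[X_N]=\frac1N\sum_i\phi_j(x_i)r_i\sum_{Q\subset LO_i\text{ good}}\int_QF_j(\theta_yX_N)\,\d y+O(\delta).
\]
The function $F_j$ is local. So replacing $X_N$ by $X_Q$ changes the integral over $Q$ by at most $C(\|X_N-X_Q\|_{TV(Q)}+\ell_i^{d-1})$. By \eqref{eq:block}, by $\ell_i^{-1}\le\delta r_i$ and by the bound on $|F|$, the total change has mean $O(\delta)$. The variables $\int_QF_j(\theta_yX_Q)\,\d y$ are independent and bounded, with mean $|Q|P^{x_i}(F_j)$. The modified sum therefore has variance $o(1)$ as $N\to\infty$, and its mean is
\[
\sum_iv_iu_j(x_i)=\int\phi_jF_j\,\d\bP+O(\delta).
\]
Consequently $\limsup_N\E\dist(\bP_N[X_N],\bP)\le C\delta+2^{1-J}$. Let $\delta\to0$ and then $J\to\infty$. Together with \eqref{eq:limsup}, a diagonal argument proves (II). This completes the proof of Theorem \ref{thm:gamma}.\qed

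\medskip
We can now read off the asymptotics of \eqref{eq:ET}. Minimizers exist by \cite{GKR}.

\begin{corollary}\label{cor:lda}
Let $0\le s<d$, $T\ge0$ and $\eps=TN^{s/d}$. Let $\rho$ satisfy (A), (B) and $\rho\log\rho\in L^1$. Then
\[
I_{N,\eps}[\rho]=N^2D(\rho)-\alpha_N+N^{1+\frac sd}\Big(\int\big(e_T(\rho)+T\rho\log\rho\big)\,\d x+o(1)\Big),
\]
with $e_T$ as in \eqref{eq:scaling}. If $X_N$ corresponds to a minimizer and $\bP$ is a limit point of $\E\bP_N[X_N]$, then for $\rho$-almost every $x$ the law $P^x$ minimizes $\WW+T\EE$ among the stationary laws of intensity $\rho(x)$.
\end{corollary}

\begin{proof}
The fluid of intensity $\rho_N$ has bounded $\CC_N$. By Theorem \ref{thm:gamma} and the compactness of $\KK$, the minimum of $\CC$ is finite, the minima of $\CC_N$ over $\Sym(\rho)$ converge to it, and $\bP$ minimizes $\CC$. In view of \eqref{eq:rescaled}, both claims follow from
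\begin{equation}\label{eq:min}
\min\CC=\int e_T(\rho)\,\d x.
\end{equation}
The inequality $\ge$ is clear. For the converse, choose a sequence of laws of intensity $1$ whose values $(\WW,\EE)$ are dense in the set of all such values. Given $x$, take the first law in the sequence that is optimal up to $\delta$ at temperature $T\rho(x)^{-s/d}$, and dilate it to intensity $\rho(x)$. This choice is measurable and defines an admissible field with cost at most $\int e_T(\rho)+C\delta$.
\end{proof}

\begin{corollary}\label{cor:uniform}
Let $s>0$. The function $f$ is concave, nondecreasing and continuous on $[0,\infty)$. It tends to $0$ at infinity, and $f(0)<f(T)\le0$ for $T>0$. For $\rho$ as in Corollary \ref{cor:lda}, formula \eqref{eq:main} holds uniformly in $\eps\ge0$.
\end{corollary}

\begin{proof}
Concavity and monotonicity follow from the definition, and the Poisson law gives $f\le0$. As $T\to\infty$, almost minimizers have $\EE\le C/T$. By Pinsker's inequality they converge to $\Poi(1)$, so $\liminf V_a\ge1$ for each $a$. Fatou's lemma then gives $f(T)\to0$.

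Put $G_N(T)=\min_{\Sym(\rho)}\CC_N-T\beta_N/N$. Consider first $\rho=\one_{Q_1}$. Gluing $j^d$ independent copies of a minimizer by Lemma \ref{lem:glue} and letting $j\to\infty$ gives $f(T)\le G_N(T)+T\beta_N/N$ for every $N$. For fixed $N$, the $\Gamma$-convergence theorem of \cite{GKR} gives $I_{N,\eps}\to I_{N,0}$ as $\eps\to0$, that is, $G_N(0+)=G_N(0)$. Hence $f(0+)\le\lim_NG_N(0)=f(0)$, and $f$ is continuous. Also $f(0)\le G_1(0)=-D(\one_{Q_1})<0$. By concavity and $f(\infty)=0$, this implies $f(T)>f(0)$ for $T>0$.

For general $\rho$, the functions $G_N$ are nondecreasing, and testing with $\rho^{\otimes N}$ shows that $G_N\le0$. They converge pointwise to $\int e_T(\rho)$, which is continuous in $T$ and vanishes at infinity. The convergence is therefore uniform.
\end{proof}

\section{Large deviations and duality for Riesz-type costs}\label{sec:ldp}

Since (I) holds without the marginal constraint, Theorem \ref{thm:gamma} also describes Gibbs measures. The passage from $\Gamma$-convergence of relative entropies to large deviations is classical \cite{Mar}. We include the short argument.

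\begin{theorem}[Large deviations for all exponents]\label{thm:ldp}
Let $0\le s<d$ and $T>0$, and let $\rho$ satisfy (A) and (B). Let $\pi^N\to\pi$ in $L^1$ be probability densities with $\KL(\rho|\pi^N)\to\KL(\rho|\pi)<\infty$. Define probability measures on $(\R^d)^N$ by
\[
\GG_N=\frac1{\mathcal Z_N}\,e^{-H(X|\rho_N)/T}\,(\pi^N)^{\otimes N},\qquad X=\sum_i\delta_{Lx_i}.
\]
Then
\begin{equation}\label{eq:Z}
\lim_{N\to\infty}-\frac TN\log\mathcal Z_N=\int e_T(\rho)\,\d x+T\KL(\rho|\pi).
\end{equation}
Under $\GG_N$, the empirical field $\bP_N[X]$ satisfies a large deviation principle on $\KK$ with speed $N$ and good rate function $\mathcal I=(\CC-\min\CC)/T$.
\end{theorem}

\begin{proof}
For every symmetric probability measure $\gamma$,
\begin{equation}\label{eq:gibbsvar}
T\KL(\gamma|\GG_N)=\E_\gamma H(X|\rho_N)+T\KL\big(\gamma|(\pi^N)^{\otimes N}\big)+T\log\mathcal Z_N.
\end{equation}
Let $\gamma_N$ be the plans given by (II) for a field $\bP$. By \eqref{eq:poisson} and \eqref{eq:change}, the first two terms on the right then add up to at most $N(\CC[\bP]+T\KL(\rho|\pi)+o(1))$. The left side is nonnegative, so \eqref{eq:min} gives the upper bound in \eqref{eq:Z}. Taking $\gamma=\GG_N$ and applying Proposition \ref{prop:liminf} along subsequences gives the lower bound.

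Let $\mathcal U\subset\KK$ be open, and let $\bP\in\mathcal U$ have finite cost. The plans $\gamma_N$ above satisfy $\gamma_N(\bP_N\in\mathcal U)\to1$ and $\KL(\gamma_N|\GG_N)\le N(\mathcal I[\bP]+o(1))$. For any event $\mathcal A$ we have the entropy inequality
\begin{equation}\label{eq:entineq}
\gamma_N(\mathcal A)\log\frac1{\GG_N(\mathcal A)}\le\KL(\gamma_N|\GG_N)+\log2.
\end{equation}
It gives $\liminf N^{-1}\log\GG_N(\bP_N\in\mathcal U)\ge-\mathcal I[\bP]$.

Next let $\mathcal B\subset\KK$ be a closed ball. Whenever $\{\bP_N\in\mathcal B\}$ has positive probability, let $\gamma_N$ be $\GG_N$ conditioned on this event. Then $\KL(\gamma_N|\GG_N)=-\log\GG_N(\bP_N\in\mathcal B)$, and $\E_{\gamma_N}\bP_N\in\mathcal B$ by convexity. Applying Proposition \ref{prop:liminf} along subsequences in \eqref{eq:gibbsvar}, and using \eqref{eq:Z}, we get
\[
\limsup\frac1N\log\GG_N(\bP_N\in\mathcal B)\le-\inf_{\mathcal B}\mathcal I.
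\]
Since $\KK$ is compact and $\mathcal I$ is lower semicontinuous, a finite covering extends this bound to all closed sets.
\end{proof}

\begin{remark}[Jellium and confined gases]\label{rem:gas}
Take $\pi^N=\rho=\one_\Omega$, where $\Omega$ is any set of measure one, bounded if $s=0$. Then \eqref{eq:Z} says that the excess free energy per particle of jellium in $N^{1/d}\Omega$ converges to $f(T)$. This is the interpretation of $f$ given in the introduction.

The theorem also covers the confined gas with density proportional to $e^{-(c+N\sum V(x_i))/\eps}$, where $\eps=TN^{s/d}$. Suppose that its equilibrium measure has a bounded, compactly supported density $\rho$. That is, for a suitable constant, the function $V_{\rm eff}=w*\rho+V-\text{const}$ is nonnegative and vanishes $\rho$-almost everywhere. Suppose also that $e^{-tV_{\rm eff}}\in L^1$ for some $t>0$. By \eqref{eq:split}, the gas is $\GG_N$ with $\pi^N$ proportional to $e^{-NV_{\rm eff}/\eps}$. The hypotheses hold by dominated convergence, with $\pi$ uniform on $\{V_{\rm eff}=0\}$. Thus $-\eps\log\int e^{-(c+N\sum V)/\eps}$ equals $N^2\int V\rho$ plus the expansion in Corollary \ref{cor:lda}.

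For $d=1$, $s=0$ and $V(x)=x^2/4$, the density $\rho$ is the semicircle law, with $\int\rho\log\rho=\frac12-\log2\pi$. The partition function is Mehta's integral
\[
\Big(\frac{2T}N\Big)^{\frac N2+\frac{N(N-1)}{4T}}(2\pi)^{\frac N2}\prod_{j=1}^N\frac{\Gamma(1+\frac j{2T})}{\Gamma(1+\frac1{2T})}.
\]
Stirling's formula then gives $f(T)=\frac12\log\frac{eT}\pi+T\log\Gamma(1+\frac1{2T})$.
\end{remark}

We turn to the dual problem. After optimizing over additive constants, the dual functional of \cite{GKR} is
\[
\mathcal D(u)=N\int u\rho\,\d x-\eps\log\int_{(\R^d)^N}e^{(u(x_1)+\dots+u(x_N)-c)/\eps}\,\d x_1\cdots\d x_N.
\]
We allow $u=-\infty$ on $\{\rho=0\}$. An explicit potential attains its supremum to the precision of \eqref{eq:main}.

\begin{corollary}
In the setting of Corollary \ref{cor:lda}, let $T>0$ and $u_N=Nw*\rho+\eps\log\rho$. Let $\gamma_N$ minimize \eqref{eq:ET}, and let $\GG_N$ be defined with $\pi^N=\rho$. Then
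\[
I_{N,\eps}[\rho]-\mathcal D(u_N)=\eps\KL(\gamma_N|\GG_N)=o(N^{1+\frac sd}).
\]
Under $\gamma_N$, the distance from $\bP_N[X]$ to the set of minimizers of $\CC$ tends to $0$ in probability.
\end{corollary}

\begin{proof}
By \eqref{eq:split}, $\GG_N$ has density proportional to $e^{(\sum u_N(x_i)-c)/\eps}$, which gives the identity. By \eqref{eq:gibbsvar}, \eqref{eq:Z} and Corollary \ref{cor:lda}, we have $\KL(\gamma_N|\GG_N)=o(N)$. The last claim follows from \eqref{eq:entineq} and the large deviation upper bound.
\end{proof}

\section{The Gibbs property of the limiting processes}\label{sec:gibbs}

The potential $\sum_{y\in X}w(y)$ of an infinite stationary configuration diverges. We show that for a minimizer it converges after the background is subtracted, and that it determines the conditional intensity of the process. By Corollary \ref{cor:lda}, minimizers exist and include all local limits of optimal entropic plans.

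\begin{theorem}\label{thm:gibbs}
Let $0<s<d$ and $T,r>0$. Let $P$ minimize $\WW+T\EE$ among the stationary laws of intensity $r$. For every $\chi\in C_c^\infty(\R^d)$ that equals $1$ near $0$, the limit
\begin{equation}\label{eq:Phi}
\Phi(X)=\lim_{R\to\infty}\int w(y)\chi(y/R)\,\big(\d X(y)-r\,\d y\big)
\end{equation}
exists in $L^1(P)$ and does not depend on $\chi$. There is a translation-invariant function $z\colon\NN\to(0,\infty)$ such that, for all measurable $F\ge0$,
\begin{equation}\label{eq:gnz}
\E_P\sum_{x\in X}F(x,X-\delta_x)=\E_P\int F(x,X)\,z(X)\,e^{-\Phi(\theta_xX)/T}\,\d x.
\end{equation}
In particular, $P$ is not number rigid: if $B$ is a bounded set of positive measure, then $X(B)$ is not almost surely equal to a function of $X|_{B^c}$.
\end{theorem}

Identity \eqref{eq:gnz} is the Georgii--Nguyen--Zessin form of the grand-canonical Gibbs equations \cite{NZ}. The activity $z$ is constant when $P$ is ergodic. Step 1 below follows the classical idea of selecting an equilibrium state by a small perturbation of the energy \cite{Isr}.

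\begin{proof}
By scaling we may take $r=1$. Let $\rho=\one_{Q_1}$, $b=\rho_N=\one_{Q_L}$ and $\bP=\rho\,\d x\otimes P$. Then $\CC[\bP]=f(T)=\min\CC$.

\emph{Step 1: approximation by finite Gibbs measures.} We allow any number of points in $Q_L$. For $a\in[L,2L]$, the function $\psi_a*(X-b)$ has integral $a^{d/2}(|X|-N)\int\psi$, and its support has measure at most $Ca^d$. By the Cauchy--Schwarz inequality and \eqref{eq:stability},
\[
H(X|b)\ge C^{-1}L^{-s}(|X|-N)^2-C|X|.
\]
Since $L^s=o(N)$, every sequence of processes in $Q_L$ with $\CC_N$ bounded above satisfies $\E|X|/N\to1$. By Proposition \ref{prop:liminf} and (II), the infimum of $\CC_N$ over all processes in $Q_L$ tends to $f(T)$.

Put $\Delta(X)=\dist(\bP_N[X],\bP)$. For $\delta>0$, the functional $\CC_N+\delta\,\E\Delta$ is minimized by the process whose density with respect to $\Poi(b)$ is proportional to
\[
\exp\big(-(H(X|b)+\delta N\Delta(X))/T\big).
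\]
Comparison with the sequence in (II) shows that this minimizer satisfies $\E\Delta\to0$ and $\CC_N\to f(T)$. The same holds if $\delta=\delta_N$ tends to $0$ slowly enough. Call the resulting process $X_N$.

Adding a point $x$ changes $H(X|b)$ by $w*(X-b)(x)$, and it changes $N\Delta$ by at most $1$. Let $U_N=w*(X_N-b)$. Mecke's formula for the Poisson process gives
\begin{equation}\label{eq:gnzN}
\E\sum_{x\in X_N}F(x,X_N-\delta_x)=\E\int_{Q_L}F(x,X_N)\lambda_N(x)\,\d x,\qquad|T\log\lambda_N+U_N|\le\delta_N.
\end{equation}

\emph{Step 2: a bound on the potential.} From the definition of $H$,
\[
2H(X|b)=\sum_{x\in X}w*(X-\delta_x-b)(x)-\int_{Q_L}w*(X-b)\,\d x.
\]
Apply \eqref{eq:gnzN} to $F(x,X)=w*(X-b)(x)$, which is bounded below for fixed $N$. With \eqref{eq:stability}, we get
\[
\E\int_{Q_L}U_N(1-\lambda_N)\,\d x=-2\,\E H(X_N|b)\le CN.
\]
We have $\lambda_N\le\frac13$ where $U_N\ge C$, and $\lambda_N\ge3$ where $U_N\le-C$. So $U_N(1-\lambda_N)\ge\frac12|U_N|(1+\lambda_N)-C$, and
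\begin{equation}\label{eq:L1}
\E\int_{Q_L}|U_N|\,(1+\lambda_N)\,\d x\le CN.
\end{equation}

\emph{Step 3: passing to the limit.} Let $y$ be uniform in $(\sqrt L,L-\sqrt L)^d$ and independent of $X_N$. The process $\tilde X_N=\theta_yX_N$ converges in law to $P$, and its intensity is at most $2$ for large $N$. By \eqref{eq:stability} we have $\E\|X_N-b\|_*^2\le CN$, so $\tilde X_N(B)$ is bounded in $L^2$ for every ball $B$.

The kernel $w_1=w-w_0$ is smooth and equals $w$ outside $B_1$. Hence $\nabla^{d+1}w_1\in L^1$. Put $\Psi_N=w_1*(X_N-b)(y+\cdot)$. By \eqref{eq:L1} and $w_0\in L^1$,
\[
\limsup_N\E\int_B\big(|\Psi_N|+|\nabla^{d+1}\Psi_N|\big)\le C|B|
\]
for every ball $B$. The embedding $W^{d+1,1}(B)\subset C(\bar B)$ is compact, so $\Psi_N$ is tight in $C(\R^d)$. Along a subsequence, $(\tilde X_N,\Psi_N)$ converges in law to a stationary pair $(X,\Psi)$, where $X$ has law $P$. The stationary field
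\[
U=w_0*(X-1)+\Psi
\]
satisfies $\E|U(0)|<\infty$. For fixed $x$, almost surely $x$ is not a point of $X$. Hence $(\tilde X_N,U_N(y+x))$ converges in law to $(X,U(x))$. By \eqref{eq:L1}, the variables $\lambda_N(y+x)$ are bounded in $L\log L$, locally uniformly in $x$, and so they are uniformly integrable.

Let $F$ be bounded and continuous, with compact support in $x$. Apply \eqref{eq:gnzN} to $F(x-y,\theta_yX)$, average over $y$, and let $N\to\infty$. Both sides are uniformly integrable, and we obtain
\begin{equation}\label{eq:gnzU}
\E\sum_{x\in X}F(x,X-\delta_x)=\E\int F(x,X)\,e^{-U(x)/T}\,\d x.
\end{equation}
This is an equality of measures on $\R^d\times\NN$, so it holds for all measurable $F\ge0$.

\emph{Step 4: identification of $U$.} Let $\bar U$ be the conditional expectation of $U(0)$ given the invariant $\sigma$-field of $(X,\Psi)$. For $\zeta\in L^1$ with $\int\zeta=1$, write $\zeta_R=R^{-d}\zeta(\cdot/R)$. By the mean ergodic theorem, $\zeta_R*U(0)\to\bar U$ in $L^1$ as $R\to\infty$.

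First take $\zeta\in C_c^\infty$ with vanishing moments of orders $1,\dots,d$. By Taylor's formula, $w_1-\zeta_R*w_1$ is continuous and integrable. We have
\[
\Psi_N-\zeta_R*\Psi_N=(w_1-\zeta_R*w_1)*\big(\tilde X_N-b(y+\cdot)\big).
\]
This identity passes to the limit, because the intensity bound makes the contribution of the tail of the kernel small in $L^1$, uniformly in $N$. Adding the terms with $w_0$, we get $U-\zeta_R*U=K_R*(X-1)$, where $K_R=w-\zeta_R*w\in L^1$. Therefore
\begin{equation}\label{eq:ident}
U(0)-\bar U=\lim_{R\to\infty}K_R*(X-1)(0)\qquad\text{in }L^1.
\end{equation}
The right side is a function of $X$ alone, which we call $\Phi(X)$. By stationarity, $U(x)=\bar U+\Phi(\theta_xX)$. Now \eqref{eq:gnzU} becomes \eqref{eq:gnz} with $z(X)=\E(e^{-\bar U/T}|X)$. This function is positive and invariant. It is almost surely finite because $\E e^{-U(0)/T}=1$ by \eqref{eq:gnzU}.

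We next show that $\Phi$ is given by \eqref{eq:Phi}. Given $\chi$, define $\zeta'$ by
\[
\hat\zeta'=1-\widehat{w\chi}/\hat w=\widehat{w(1-\chi)}/\hat w,
\]
where $\hat w$ is a positive multiple of $|p|^{s-d}$. Near $0$, $\hat\zeta'$ equals $1$ minus $|p|^{d-s}$ times a smooth function. Away from $0$ it is smooth, and it decreases rapidly together with its derivatives, since $w(1-\chi)$ is smooth and is homogeneous at infinity. Hence $\zeta'$ is smooth and $O(|x|^{s-2d})$, and $\int\zeta'=1$. Put $K'_{R'}=w\chi(\cdot/R')$. Taking Fourier transforms shows that
\[
K_R-\zeta'_{R'}*K_R=K'_{R'}-\zeta_R*K'_{R'}.
\]
Convolve this with $X-1$ and let $R\to\infty$. By \eqref{eq:ident}, the left side tends to $U-\zeta'_{R'}*U$. By \eqref{eq:dominant} we have $S(\{0\})=0$, so the spatial density of $X$ is almost surely $1$. The ergodic theorem then shows that the right side tends to $K'_{R'}*(X-1)$. Letting $R'\to\infty$, we get $K'_{R'}*(X-1)(0)\to U(0)-\bar U$. This is \eqref{eq:Phi}, after a reflection of $\chi$.

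Finally, suppose that $X(B)=n(X|_{B^c})$ almost surely for some measurable function $n$. Take $F(x,X)=\one_B(x)\one\{X(B)=n(X|_{B^c})\}$ in \eqref{eq:gnz}. The left side vanishes and the right side is positive, which is a contradiction.
\end{proof}

\begin{remark}
Subtracting \eqref{eq:Phi} for two different cutoffs and using stationarity gives, for every $\varphi\in C_c^\infty(\R^d)$,
\[
\E_P\Big|\int\varphi(y/R)\,\big(\d X(y)-r\,\d y\big)\Big|=o(R^s).
\]
For $s\le d/2$ these fluctuations are smaller than those of a Poisson process, although the process is not number rigid.
\end{remark}

\end{document}
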